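\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\oH}{\overline H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quenched rate functions in a stationary potential]{Classification of the quenched rate functions of Brownian motion in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

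\begin{abstract}
We determine which functions occur as the quenched large deviation rate function of Brownian motion in a stationary ergodic potential in dimension $d\ge2$. They are the convex even functions $I$ with $I(0)=0$ such that $I(x)-|x|^2/2$ is non-negative and bounded and $s\mapsto I(\sqrt s\,x)$ is concave. Each of them comes from a bounded smooth potential with polynomially decaying correlations. This classifies the Lyapunov exponents, and it solves the inverse problem of stochastic homogenization for the Hamiltonian $\frac12|p|^2-V$, with or without viscosity. It also shows that, under a constant drift, the law of large numbers can fail inside the ballistic phase. Finally, we find which rate functions can be reached from a given bounded potential by arbitrarily small changes in $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(Z_t)_{t\ge0}$ be a standard Brownian motion in $\R^d$, $d\ge2$, with law $P_z$ when it starts from $z$. Let $(\tau_x)_{x\in\R^d}$ be a jointly measurable, measure preserving and ergodic action on a standard probability space $(\Omega,\mathcal F,\PP)$. A \emph{potential} is a field $V(x,\omega)=V_0(\tau_x\omega)$ with $V_0\ge0$. The quenched path measure with drift $h\in\R^d$ is
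\begin{equation}
Q^h_{t,\omega}=\frac1{S^h_{t,\omega}}\exp\Big(h\cdot Z_t-\int_0^tV(Z_s,\omega)\,ds\Big)P_0,
\end{equation}
where $S^h_{t,\omega}$ is the normalization.

We work with two classes of potentials. The first consists of the bounded measurable potentials; $\cV_M$ denotes those with values in $[0,M]$. The second is the class of Boivin and L\^e \cite[Theorem 1.1]{BL}, with the normalization $\inf V=0$:
\begin{itemize}
\item[(BL)] The variable $\sup_{|x|<1}V(x)$ belongs to the Lorentz space $L_\PP(d,1)$, and the bottom $\lambda_V$ of the spectrum of $-\frac12\Delta+V$ is $0$. If $d=2$, there are also $\eps,\rho>0$ and a random point $u$ with $\EE|u|^2<\infty$ such that $\Leb(\{V>\eps\}\cap B(u,\rho))>\eps$ a.s.
\end{itemize}
In both classes the \emph{free energy}
\begin{equation}\label{free}
\Lambda_V(h)=\lim_{t\to\infty}\frac1t\log S^h_{t,\omega}
\end{equation}
exists a.s.\ and is deterministic. Write $L_V=\Lambda_V^*$ for its Legendre transform. Almost surely, the laws of $Z_t/t$ under $Q^0_{t,\omega}$ satisfy a large deviation principle (LDP) with the \emph{rate function}
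\[
I_V=L_V-L_V(0).
\]
Under $Q^h_{t,\omega}$ the rate is $L_V(x)-h\cdot x+\Lambda_V(h)$. Its zero set is the subdifferential $\partial\Lambda_V(h)$, so $Z_t/t$ tends to $\nabla\Lambda_V(h)$ whenever this gradient exists. Under (BL) these facts follow from \cite{BL} and Varadhan's lemma, and $L_V(0)=0$. For bounded potentials we recall the argument in Lemma \ref{bounded}.

The LDP goes back to Sznitman \cite{Sz94,Sz98} for Poissonian potentials. It was extended to regular stationary potentials by homogenization \cite{LS,KRV,AT}, and to the class (BL) in \cite{BL}. These theorems give little information about $I_V$ beyond convexity and quadratic bounds. Yet $I_V$ governs the behavior of the path: which drifts make it ballistic, how its velocity sets in, and whether there are further phase transitions. Our main result says exactly what $I_V$ can be.

Let $\cL$ be the set of functions $L:\R^d\to\R$ such that
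\begin{itemize}
\item[(L1)] $L$ is convex and even;
\item[(L2)] $L(x)\ge|x|^2/2$ for all $x$, and $m(L):=\sup_x\,(L(x)-|x|^2/2)<\infty$;
\item[(L3)] for every $x$, the function $s\mapsto L(\sqrt s\,x)$ is concave on $[0,\infty)$.
\end{itemize}

\begin{theorem}\label{main}
Let $d\ge2$. For a function $I:\R^d\to\R$, the following are equivalent.
\begin{itemize}
\item[(a)] $I\in\cL$ and $I(0)=0$.
\item[(b)] $I=I_V$ for a potential $V$ which is bounded or satisfies {\rm(BL)}.
\item[(c)] $I=I_V$ for a bounded, smooth, Lipschitz and mixing potential $V$ which satisfies {\rm(BL)} and
\begin{equation}\label{cov}
\Cov(V(0),V(x))=O(|x|^{1-d+\eta})\quad\text{as }|x|\to\infty,\text{ for every }\eta>0.
\end{equation}
\end{itemize}
\end{theorem}

For an isotropic medium, (L3) says that the ratio of the speed to the drift never decreases as the drift grows. Theorem \ref{main} shows that this is essentially the only law. The ballistic transition can have any exponent, and it can be followed by a dense set of first-order transitions. We can moreover arrange that the path has no limiting velocity at any of these.

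The model for Theorem \ref{main} is the theorem of H\"aggstr\"om and Meester \cite{HM}. They completed Boivin's shape theorem \cite{Bo} by showing that every symmetric convex body is a limit shape of stationary first-passage percolation. Here one potential has to produce a whole family of norms, the Lyapunov exponents $(\alpha_\lambda)_{\lambda\ge0}$, and these norms constrain each other. In homogenization, $\Lambda_V$ is an effective Hamiltonian, and the question is one of the inverse problems studied for periodic media in \cite{LTY,JTY}. The realization theorem of \cite{JTY} concerns a single convex set, a rational polytope, for first-order front propagation in $d\ge3$. We know of no earlier classification of the rate functions, or of the effective Hamiltonians of $\frac12|p|^2-V$, for $d\ge2$.

Several ideas are borrowed. For regular potentials, (L3) amounts to the concavity of the squared Lyapunov exponent. Ruess \cite{Ru16} derived this from the variational formula of Schroeder \cite{Sc} and Ruess \cite{Ru14}. Our proof of (L3) needs no regularity. It combines the quotient of two positive supersolutions (see \cite{DFP}) with the exponential weights of Agmon and Davies \cite{Ag,Da}. Sparse highways appear in \cite{He,HM,AB,JTY}, and Ruess \cite{Ru16} used lines of low potential to show that Lyapunov exponents are not continuous in $V$.

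The main new step is Proposition \ref{surgery}. It inserts into an \emph{arbitrary} bounded potential a sparse family of zigzag channels which add one prescribed parabola to the free energy and nothing else, with an error that is uniform over \emph{all} drifts. Condition (L3) is what makes the target free energy a supremum of such parabolas.

The theorem is false for $d=1$, where $\alpha_\lambda$ is analytic in $\lambda>0$ \cite{CL}. It does not decide whether $\Lambda_V$ is differentiable for a particular model such as the Poissonian potential. It shows that a proof would have to use more than stationarity, smoothness and \eqref{cov}. For differentiability results in related models with independence, see \cite{BE,JRS}.

Section 2 states the two halves of Theorem \ref{main} in a stronger form, together with the intermediate results. They are proved in Section 3, which ends with the application to constant drifts. Section 4 contains examples.

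{\bf Notations.} $B(y,R)$ is the open Euclidean ball and $B(y)=B(y,1)$. The principal Dirichlet eigenvalue of $-\frac12\Delta$ in $B(0)$ is $\lambda_d$. We write $p_t(y,z)$ for the Gaussian kernel and $r_V(t,y,z)$ for the symmetric Feynman--Kac kernel, which is $p_t(y,z)$ times the Brownian bridge expectation of $\exp(-\int_0^tV(Z_s)ds)$. Expectation for Brownian motion with drift $h$ started at $z$ is $E^h_z$. We set
\begin{equation}\label{defU}
U_V^{h,\lambda}(y)=\int_0^\infty\!\!\int e^{-\lambda t+h\cdot(z-y)}r_V(t,y,z)\,dz\,dt
=E_y^h\int_0^\infty e^{-\int_0^t(V(Z_s)+\lambda-|h|^2/2)\,ds}\,dt .
\end{equation}
For a potential this is a stationary field. By \eqref{free}, $U_V^{h,\lambda}(0)$ is a.s.\ finite if $\lambda>\Lambda_V(h)$ and a.s.\ infinite if $\lambda<\Lambda_V(h)$. The constants $c,C$ may change from line to line.

\section{Main Results}

We begin with the necessary condition.

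\begin{theorem}\label{necessity}
If $V$ is bounded or satisfies {\rm(BL)}, then $L_V\in\cL$ and $I_V\in\cL$.
\end{theorem}

The converse holds over every free ergodic system, and near every bounded potential. The action is \emph{free} if a.s.\ $\tau_x\omega\ne\omega$ for all $x\neq0$. Translations of a Poisson cloud are an example.

\begin{theorem}[Realization]\label{local}
Suppose that the action is free. Let $V\in\cV_M$, let $L\in\cL$ with $m(L)<M$, and put $\Lambda=L^*$. Then $V$ belongs to the $L^1(\PP)$ closure of $\{V'\in\cV_M:L_{V'}=L\}$ if and only if $L\le L_V$.

In that case the approximating potentials can be chosen with the following property.
\begin{itemize}
\item[(O)] Almost surely, for every $h\in\R^d$ and every exposed point $x$ of $\partial\Lambda(h)$, there is a sequence of times $t\to\infty$ along which the law of $Z_t/t$ under $Q^h_{t,\omega}$ converges to $\delta_x$.
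\end{itemize}
\end{theorem}

A compact convex set with more than one point has at least two exposed points. So under (O), the law of large numbers holds at $h$ \emph{if and only if} $\Lambda$ is differentiable at $h$.

Taking $V\equiv M$ realizes every $L\in\cL$ with $m(L)<M$. This range is exact, because $m(L_V)\le\EE V_0<M$ for every other $V\in\cV_M$. Taking $L(x)=|x|^2/2$ and using Lemma \ref{bounded} completes the picture of the discontinuity found in \cite{Ru16}: over a free system, the map $V\mapsto L_V$ on $\cV_M$ is $L^1$-continuous at $V$ if and only if $L_V(x)\equiv|x|^2/2$.

For a bounded Lipschitz potential, $\Lambda_V$ is the effective Hamiltonian of
\[
\partial_tu=\tfrac\eps2\Delta u+\tfrac12|\nabla u|^2-V(x/\eps)
\]
\cite{LS,KRV}. Let $\oH_V$ be the effective Hamiltonian of the same equation without the Laplacian \cite{So,RT}.

\begin{theorem}[Inverse problem]\label{regular}
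Let $L\in\cL$ and $M>m(L)$. There is a potential $V\in\cV_M$, which is a factor of a marked Poisson process, such that
\[
\Lambda_V=\oH_V=L^*.
\]
It is smooth and $1$-Lipschitz, and it satisfies \eqref{cov} and {\rm(O)}. If $L(0)=0$ it satisfies {\rm(BL)}. Conversely, $(\oH_V)^*\in\cL$ for every bounded Lipschitz potential.
\end{theorem}

Thus the viscous and the first-order equations have the same set of effective Hamiltonians, namely $\{L^*:L\in\cL\}$. Theorems \ref{necessity} and \ref{regular} together give Theorem \ref{main}.

We next restate the classification for Lyapunov exponents. Let $H(y)$ be the hitting time of $\overline{B(y)}$, and put $e_\lambda(z,y)=E_z[\exp(-\int_0^{H(y)}(\lambda+V)(Z_s)ds);H(y)<\infty]$. Under (BL), the results of \cite[Section 2]{BL} say the following. The a.s.\ limits $\alpha_\lambda(x)=-\lim_n n^{-1}\log e_\lambda(0,nx)$ are seminorms. They are continuous, concave and increasing in $\lambda\ge0$. For some $m<\infty$,
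\begin{equation}\label{alpha}
2\lambda|x|^2\le\alpha_\lambda(x)^2\le2(\lambda+m)|x|^2 .
\end{equation}
Finally, $I_V(x)=\sup_{\lambda\ge0}(\alpha_\lambda(x)-\lambda)$.

\begin{cor}\label{lyap}
A family of seminorms $(\alpha_\lambda)_{\lambda\ge0}$ is the family of Lyapunov exponents of a potential satisfying {\rm(BL)} if and only if \eqref{alpha} holds for some $m$ and, for each $x$, the function $\lambda\mapsto\alpha_\lambda(x)^2$ is continuous and concave on $[0,\infty)$.
\end{cor}

We now state the intermediate results. The first is a standard consequence of subadditivity. We include it because we need it without regularity and without a condition on $\lambda_V$.

\begin{lemma}\label{bounded}
Let $V\in\cV_M$. There is $c_1=c_1(d,M)$ such that $a_V(t,y,z):=c_1-\log r_V(t-2,y,z)$ has the following properties. The function
\begin{equation}\label{inf}
L_V(x)=\inf_{t\ge3}t^{-1}\,\EE\,a_V(t,0,tx)
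\end{equation}
is convex and even, and $0\le L_V(x)-|x|^2/2\le\EE V_0$. Almost surely, $-t^{-1}\log r_V(t,0,tx)\to L_V(x)$ locally uniformly in $x$. Consequently \eqref{free} holds locally uniformly in $h$, with $\Lambda_V=L_V^*$, and the LDP holds. For each $x$, the map $V\mapsto L_V(x)$ is upper semicontinuous on $\cV_M$ for the $L^1(\PP)$ distance.
\end{lemma}

Call a locally Lipschitz function $\varphi$ a \emph{$\lambda$-weight} for $V$ if
\begin{equation}\label{weight}
\int\tfrac12|\nabla\varphi|^2f^2\le\int\tfrac12|\nabla f|^2+(V+\lambda)f^2\qquad\text{for all }f\in C_c^\infty(\R^d).
\end{equation}
This holds in particular when $\frac12|\nabla\varphi|^2\le V+\lambda$ a.e.

\begin{lemma}\label{agmon}
Let $\varphi(z)=h\cdot z+\psi(z)$ be a $\lambda$-weight for $V$.

{\rm(i)} If $V$ is a potential which is bounded or satisfies {\rm(BL)}, and $\psi$ is a stationary field, then $\Lambda_V(h)\le\lambda$.

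{\rm(ii)} If $V:\R^d\to[0,M]$ is measurable and $\psi$ is bounded, then $U_V^{h,\lambda'}$ is bounded for every $\lambda'>\lambda$.
\end{lemma}

A \emph{channel function} is a function
\[
q_{v,b}(h)=\tfrac12(v\cdot h)^2-b=\sup_{\sigma\ne0}\big(\sigma v\cdot h-\tfrac12\sigma^2-b\big),\qquad 0<|v|<1,\quad b\ge0 .
\]
One should think of a wide corridor in the direction $v$, on which the potential equals $b$, and which winds so as to be $1/|v|$ times longer than a straight line.

\begin{lemma}\label{parabolas}
If $L\in\cL$, then $L^*$ is a supremum of channel functions.
\end{lemma}

\begin{prop}[Insertion of a channel]\label{surgery}
Suppose that the action is free. Let $V\in\cV_M$, let $q=q_{v,b}$ be a channel function, and let $\sigma\ne0$ and $\eps,R>0$. There is $V'\in\cV_M$ such that
\begin{itemize}
\item[(i)] $\Lambda_{V'}\le\max(\Lambda_V,q)+\eps$ on the whole of $\R^d$;
\item[(ii)] $L_{V'}(\sigma v)\le\frac12\sigma^2+b+\eps$;
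\item[(iii)] $V'=V$ on $B(0,R)$ outside an event of probability $\eps$.
\end{itemize}
\end{prop}

\section{Proofs}

\textbf{Proof of Lemma \ref{bounded}.}
Write $r=r_V$ and $a=a_V$. We have $e^{-Mt}p_t\le r(t,\cdot,\cdot)\le p_t$ and $|y'-z|^2/(1+s)\le|y-z|^2+|y-y'|^2/s$. These give, with $c_0=M+d/2$,
\begin{equation}\label{harnack}
r(t,y,z)\le\exp\Big(c_0(1+s)+\frac{|y-y'|^2}{2s}\Big)\,r(t+s,y',z),\qquad t\ge1,\ s>0,
\end{equation}
first for $t=1$ and then for $t>1$ by the semigroup property. By symmetry the same holds in the second space variable. Restrict the semigroup identity for the times $t-1$ and $t'-1$ to a ball $B(y')$, and apply \eqref{harnack} with $s=1$ to both factors. For a suitable $c_1$ we get
\[
a(t+t',y,z)\le a(t,y,y')+a(t',y',z),\qquad t,t'\ge3 .
\]
By Kingman's theorem, $a(3n,0,3nx)/3n$ converges a.s.\ and in $L^1$. By \eqref{harnack} at both ends, $a(3n+3,y,y+(3n+3)x)\le a(3n,0,3nx)+C(x,y)$. The limit is therefore a.s.\ invariant under each $\tau_y$, so it is constant and equal to \eqref{inf}. The bounds on $L_V$ follow from $r\le p_t$ and Jensen's inequality. Subadditivity gives convexity, and hence continuity. Symmetry and stationarity show that $L_V$ is even.

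Put $f_t(x)=-t^{-1}\log r(t,0,tx)$. Suppose that $|x|,|x'|\le R$, $|x-x'|\le\eps<1$ and $(1+\eps)t\le t'\le(1+2\eps)t$. Then \eqref{harnack} gives
\[
t'f_{t'}(x')\le tf_t(x)+C_R(1+\eps t).
\]
We compare an arbitrary pair $(t,x)$, from above and from below, with pairs $(3n-2,\,3nx_j/(3n-2))$, where $x_j$ ranges over a finite $\eps/2$-net. This proves the locally uniform convergence. Since $r\le p_t$ controls the tails, Laplace's method gives \eqref{free} and the LDP. The convergence in \eqref{free} is locally uniform by convexity.

Finally, $\EE|a_V(t,0,tx)-a_{V'}(t,0,tx)|\le te^{Mt}\,\EE|V_0-V_0'|$. So \eqref{inf} is an infimum of continuous functions of $V$. \qed

\textbf{Proof of Lemma \ref{agmon}.}
Let $f_t$ solve $\partial_tf=\frac12\Delta f-Vf$ in a large ball, with Dirichlet boundary condition and $f_0=\mathbf 1_{B(y,2)}$. Put $g=e^\varphi f_t$. Since $\nabla f_t\cdot\nabla(e^{2\varphi}f_t)=|\nabla g|^2-|\nabla\varphi|^2g^2$, inequality \eqref{weight} gives $\frac d{dt}\|g\|_2^2\le2\lambda\|g\|_2^2$. Letting the ball increase to $\R^d$, we obtain
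\begin{equation}\label{davies}
\int_{B(y,2)}\int_{B(z,2)}r_V(t,\cdot,\cdot)\le C\exp\big(\lambda t-h\cdot(z-y)+\Psi(y)+\Psi(z)\big),\qquad\Psi(y):=\sup_{B(y,2)}|\psi| .
\end{equation}
If $V$ is bounded, \eqref{harnack} shows that $r_V(t,y,z)$ obeys the same bound for $t\ge1$.

For (ii), use this pointwise bound when $|z-y|\le C't$ and the Gaussian bound otherwise, with $C'$ large. This gives $\int e^{h\cdot(z-y)}r_V(t,y,z)dz\le Ct^de^{\lambda t}$ for $t\ge1$, uniformly in $y$, which proves (ii).

For (i), note that the law of $\Psi(z)$ does not depend on $z$. If $V$ is bounded, take $y=0$ and $z=tx$. We get $L_V(x)\ge h\cdot x-\lambda$ for all $x$, which is the claim.

Under (BL), \eqref{weight} forces $\lambda\ge-\lambda_V=0$. Let $\lambda'>\lambda$, and integrate \eqref{davies} against $e^{-\lambda't}dt$ with $y=0$ and $|z|>3$. By the strong Markov property at $H(z)$, the left side is at least $k(z)\int_{B(0)}e_{\lambda'}(\cdot,z)$. Here $k(z)>0$ is a function of $\sup_{B(z,2)}V$ only. The function $e_{\lambda'}(\cdot,z)$ is subharmonic outside $\overline{B(z)}$, so the last integral is at least $c\,e_{\lambda'}(0,z)$. Taking $z=nx$ gives $\alpha_{\lambda'}(x)\ge h\cdot x$. Hence $L_V(x)\ge h\cdot x-\lambda'$ for all $x$. Let $\lambda'\downarrow\lambda$. \qed

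\textbf{Proof of Theorem \ref{necessity}.}
Properties (L1) and (L2) of $L_V$ are in Lemma \ref{bounded} and in \cite[Section 2]{BL}. In particular $\Lambda_V$ is even.

Fix $h$ and $\lambda>\Lambda_V(h)$, and put $u_\pm(z)=e^{\pm h\cdot z}U_V^{\pm h,\lambda}(z)$. Almost surely, these functions are finite at $0$ and locally bounded. For bounded $V$, local boundedness follows from \eqref{harnack}. Under (BL) we have $\lambda>0$, and $u_\pm$ is the increasing limit of the bounded solutions $u_n$ of $(-\frac12\Delta+V+\lambda)u_n=e^{\pm h\cdot z}\mathbf 1_{B(0,n)}$. Local boundedness then follows from the elliptic Harnack inequality applied to $u_n-u_k$. In both cases $u_\pm$ are positive solutions of $(-\frac12\Delta+V+\lambda)u_\pm=e^{\pm h\cdot z}$. They lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$, so they are $C^1$.

Let $\Sigma=\frac12\log(u_+u_-)$ and $\varphi=\frac12\log(u_+/u_-)$. Averaging the two inequalities $\frac12\Delta\log u_\pm+\frac12|\nabla\log u_\pm|^2\le V+\lambda$ gives
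\[
\tfrac12\Delta\Sigma+\tfrac12|\nabla\Sigma|^2+\tfrac12|\nabla\varphi|^2\le V+\lambda .
\]
For $f\in C_c^\infty$ we have $\int(\Delta\Sigma+|\nabla\Sigma|^2)f^2=\int|f\nabla\Sigma-\nabla f|^2-\int|\nabla f|^2$. Hence $\varphi$ is a $\lambda$-weight. Also, $\varphi(z)-h\cdot z$ is stationary.

Now take $h_1,h_2\in\R^d$ and $\lambda_i>\Lambda_V(h_i)$, with corresponding weights $\varphi_i$. Let $\theta_1+\theta_2=1$, $\theta_i\ge0$, $s_i\ge0$ and $s=\sum\theta_is_i>0$. By the Cauchy--Schwarz inequality, $\varphi=\sum\theta_i\sqrt{s_i/s}\,\varphi_i$ satisfies $|\nabla\varphi|^2\le\sum\theta_i|\nabla\varphi_i|^2$. So $\varphi$ is a $(\sum\theta_i\lambda_i)$-weight. By Lemma \ref{agmon}(i), the vector $h=\sum\theta_i\sqrt{s_i/s}\,h_i$ satisfies $\Lambda_V(h)\le\sum\theta_i\Lambda_V(h_i)$. Therefore
\[
L_V(\sqrt s\,x)\ge\sqrt s\,h\cdot x-\Lambda_V(h)\ge\sum_i\theta_i\big(\sqrt{s_i}\,h_i\cdot x-\Lambda_V(h_i)\big).
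\]
The supremum over $h_1,h_2$ gives (L3).

A concave function on $[0,\infty)$ which is at least $s|x|^2/2$ has all its slopes at least $|x|^2/2$. Hence $L_V(x)-L_V(0)\ge|x|^2/2$, and $I_V\in\cL$ as well. \qed

\textbf{Proof of Lemma \ref{parabolas}.}
Let $x\ne0$, and let $b+\kappa s$ be a tangent line of the concave function $s\mapsto L(\sqrt s\,x)$ at $s=1$. By (L2), $b\ge0$ and $\kappa\ge|x|^2/2$. Put $v=x/\sqrt{2\kappa}$, so that $0<|v|\le1$. Since $L$ is even, $L(\sigma v)\le b+\sigma^2/2$ for all real $\sigma$, with equality when $\sigma v=x$. Thus
\[
L^*(h)\ge\tfrac12(v\cdot h)^2-b\ge h\cdot x-L(x)\qquad\text{for all }h .
\]
Take the supremum over $x\neq0$. If $|v|=1$, replace $v$ by $\theta v$ and let $\theta\uparrow1$. \qed

\subsection{Proof of Proposition \ref{surgery}}

If $b\ge M$, then $V'=V$ works, so let $b<M$. By evenness we may assume that $\sigma>0$. Choose orthonormal coordinates in which $v=(\cos\beta)e_1$, with $0<\beta<\pi/2$. In this proof the constants $C$ depend only on $d,M,v,\sigma$. The parameters $w,\ell,K,\eta,\delta,N$ are chosen in this order.

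\emph{Step 1: the channel.}
Let $0<w<1/100$ be so small that every term $C\sqrt w$ below is less than $\eps/4$. Consider the zigzag $\zeta(s)=se_1+(\tan\beta)\dist(s,2\Z)\,e_2$. Removing its corners leaves the segments
\[
J_j=\zeta\big([j+2\sqrt w,\,j+1-2\sqrt w]\big),\qquad j\in\Z .
\]
Let $W_1:\R^d\to[b,M]$ be smooth and $2e_1$-periodic, equal to $b$ within distance $w$ of $\bigcup J_j$ and to $M$ at distance $2w$ or more. Put $\rho_1=1+\tan\beta$. We need two facts.

\begin{itemize}
\item[(A)] For every $h\in\R^d$ there is a Lipschitz function $\varphi$ such that $\varphi(z)-h\cdot z$ is bounded and
\[
\tfrac12|\nabla\varphi|^2\le W_1+\max\big(q(h),\tfrac12|h|^2-M\big)+C\sqrt w\quad\text{a.e.}
\]
\item[(B)] A segment of length $1/w$ meets the $3w$-neighborhood of $\bigcup J_j$ in a set of length at most $C$.
\end{itemize}

To prove (A), write $h=h_1e_1+h_\perp$ with $h_\perp\cdot e_1=0$. We may assume that $h_1\ge0$. Let $\nu_j$ be the unit normal to $J_j$ in the $(e_1,e_2)$-plane with $\nu_j\cdot e_1=\sin\beta$. Let $\chi_j$ take values in $[0,1]$, equal $1$ within distance $2w$ of $J_j$, vanish at distance $\sqrt w$ or more, and satisfy $|\nabla\chi_j|\le2/\sqrt w$. The $\chi_j$ have disjoint supports, which lie within distance $\rho_1$ of the $e_1$-axis. Put
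\[
\kappa=h_1\sin\beta-\sqrt{(h_1^2\sin^2\beta-2M)_+}\,.
\]
Then $0\le\kappa\le h_1\sin\beta$ and $\kappa^2\le\kappa h_1\sin\beta\le2M$. Writing $[s]_a=\max(-a,\min(s,a))$, define
\[
\varphi(z)=h_1z_1-\kappa\sum_j\chi_j(z)\big[\nu_j\cdot(z-\zeta(j))\big]_{2w}+h_\perp\cdot z-[h_\perp\cdot z]_{\rho_1|h_\perp|}.
\]
The last two terms cancel on the supports of the $\chi_j$. There are three cases.
\begin{itemize}
\item Within distance $2w$ of $J_j$ we have $\nabla\varphi=h_1e_1-\kappa\nu_j$. So $|\nabla\varphi|^2=\max(h_1^2\cos^2\beta,\,h_1^2-2M)$, while $W_1\ge b\ge0$.
\item On the rest of the support of $\chi_j$ we have $W_1=M$. There $\nabla\varphi$ is within $4\kappa\sqrt w$ of a vector $h_1e_1-\theta\kappa\nu_j$ with $0\le\theta\le1$, whose norm is at most $h_1$. So $|\nabla\varphi|^2\le h_1^2+C\sqrt w$.
\item Everywhere else $W_1=M$ and $|\nabla\varphi|\le|h|$.
\end{itemize}
This proves (A), with a constant that does not depend on $h$.

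To prove (B), suppose first that the segment makes an angle of at least $\beta/2$ with the $e_1$-axis. Then its part within distance $\rho_1$ of that axis has length at most $2\rho_1/\sin(\beta/2)$. Otherwise the sine of its angle with each $J_j$ is at least $\sin(\beta/2)$. It then meets the $3w$-neighborhoods of at most $2+1/w$ of the $J_j$, each in a length at most $6w/\sin(\beta/2)$. This proves (B).

Now take $\ell$ so large that $\lambda_d/(\ell w)^2\le w$. Put $W=W_1(\cdot/\ell)$ and $\rho=\ell\rho_1$. Fact (A) holds for $W$, with the function $\ell\varphi(\cdot/\ell)$. Let $T_h=\ell/(w|h|)$, and fix $K$ so large that
\begin{equation}\label{K}
MT_h\le w,\qquad 2MT_h^2\le\ell^2w^3,\qquad P_0\Big(\sup_{s\le T_h}|Z_s|\ge\ell w\Big)\le w\qquad\text{for }|h|\ge K .
\end{equation}
Convex functions lying between $|h|^2/2-M$ and $|h|^2/2$ are uniformly Lipschitz on $B(0,K)$. So there is a finite set $\cN\subset B(0,K)$, independent of $V'$, such that (i) holds on $B(0,K)$ as soon as
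\begin{equation}\label{net}
\Lambda_{V'}(h)\le\lambda_h:=\max(\Lambda_V(h),q(h))+\eps/2\qquad\text{for all }h\in\cN .
\end{equation}
Put $\mu_h=M+\lambda_h-|h|^2/2\ge\eps/2$. Both $U_V^{h,\lambda_h}$ and $U_W^{h,\lambda_h}$ are at least $1/\mu_h$. By (A) and Lemma \ref{agmon}(ii), $U_W^{h,\lambda_h}$ is bounded.

By \eqref{harnack} and this lower bound, the stationary field $\log U_V^{h,\lambda_h}$ changes by a bounded amount over unit distances. Cover $B(0,N)$ by balls of radius $\theta N$, whose number depends only on $\theta$. The values of the field at the centers are tight. Letting $N\to\infty$ and then $\theta\to0$ gives
\begin{equation}\label{sublinear}
N^{-1}\sup_{B(0,N)}\log U_V^{h,\lambda_h}\longrightarrow0\quad\text{in probability.}
\end{equation}

\emph{Step 2: placing the channels.}
Let $\eta$ be the inverse of a large integer, let $0<\delta<\eta^2/10$, and put $D=\delta N$, where $N$ is large. We use the Rokhlin lemma for free $\R^d$-actions \cite{Li}. It provides a point process with $\cP(\tau_y\omega)=\cP(\omega)-y$ such that the cubes $y+[0,N)^d$, $y\in\cP$, are disjoint and cover the origin with probability at least $1-\eta$. The intensity of $\cP$ is at most $N^{-d}$.

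Fix $c_2>0$ with $c_2K+c_2^2/2\le\eps/2$. Call a cube \emph{good} if
\[
U_V^{h,\lambda_h}\le A:=\exp\big(c_2D/(2\sqrt d)\big)\quad\text{on the cube, for all }h\in\cN .
\]
By \eqref{sublinear}, the origin lies in a good cube with probability at least $1-2\eta$ when $N$ is large. In each good cube $y+[0,N)^d$ place the \emph{axes}
\[
\Gamma=y+[\eta^2N,(1-\eta^2)N]\times\{\eta^2Nk\},\qquad k\in\{1,\dots,\eta^{-2}-1\}^{d-1}.
\]
Distinct axes are at least $\eta^2N>10D$ apart, and the $4D$-neighborhood of an axis lies in its cube. Let $y_\Gamma$ be the left endpoint of $\Gamma$, and $|\Gamma|$ its length. Obtain $W_\Gamma$ from $W(\cdot-y_\Gamma)$ by keeping the wells around $y_\Gamma+\ell J_j$ for $0\le j\le|\Gamma|/\ell-1$, and setting the value to $M$ elsewhere. Let $\chi_\Gamma$ be smooth with values in $[0,1]$, equal to $1$ within distance $3D$ of $\Gamma$ and to $0$ beyond distance $4D$, with $|\nabla\chi_\Gamma|\le C/D$. We use translates of one such function. Define
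\[
V'=V+\sum_\Gamma\chi_\Gamma\,(W_\Gamma-V).
\]
The construction commutes with translations, so $V'\in\cV_M$.

Let $g(z)$ be the distance from $z$ to the union of the axes, and let $\cC=\bigcup_\Gamma\{W_\Gamma<M\}$. When $D\ge\rho$ we have
\begin{equation}\label{zones}
\begin{gathered}
V'\ge V\ \text{ off }\cC,\qquad \cC\subset\{g<D\},\qquad V'=M\ \text{ on }\{D\le g\le3D\},\\
V'=W_\Gamma\ge W(\cdot-y_\Gamma)\ \text{ within distance $3D$ of }\Gamma .
\end{gathered}
\end{equation}
The expected number of axes within distance $R+4D$ of the origin is at most
\begin{equation}\label{sparse}
C\Big(\frac{R+4D}{\eta^2N}\Big)^{d-1}.
\end{equation}
Since $d\ge2$, (iii) holds when $\delta$ is small and $N$ is large.

\emph{Step 3: large drifts.}
Let $|h|\ge K$, and let $X_t$ be the time spent in $\cC$ up to time $t$. The segment $\{z+sh:s\le T_h\}$ has length $\ell/w$. For large $N$ it comes near at most one channel. By (B), a path which stays within $\ell w$ of $z+sh$ has $X_{T_h}\le CwT_h$. With \eqref{K} this gives $E_z^hX_{T_h}\le CwT_h$ for all $z$.

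Since $MX_{T_h}/w\le1$, it follows that $E^h_z\exp(MX_{T_h}/w)\le1+CT_h$. By the Markov property, $E^h_0\exp(MX_t/w)\le e^{C(t+T_h)}$. Now $V'\ge(1-w)V-M\mathbf 1_\cC$, so H\"older's inequality gives
\[
E_0^h\,e^{-\int_0^tV'(Z_s)ds}\le\Big(E_0^h\,e^{-\int_0^tV(Z_s)ds}\Big)^{1-w}e^{Cw(t+T_h)} .
\]
As $\Lambda_V(h)-|h|^2/2\ge-M$, we conclude that $\Lambda_{V'}(h)\le\Lambda_V(h)+Cw$. This is (i) for $|h|\ge K$.

\emph{Step 4: bounded drifts.}
Fix $h\in\cN$, write $\lambda=\lambda_h$ and $\mu=\mu_h$, and put
\[
Y_t=\exp\Big(-\int_0^t\big(V'(Z_s)+\lambda-|h|^2/2\big)ds\Big).
\]
Let $S$ be the hitting time of $\{g=2D\}$. If $g(z)\ge2D$, then $V'\ge V$ along the path until $S$. The strong Markov property in \eqref{defU} and the bound $U_V^{h,\lambda}\ge1/\mu$ give
\begin{equation}\label{phase}
E_z^h\int_0^SY_t\,dt+\mu^{-1}E^h_z[Y_S;S<\infty]\le U_V^{h,\lambda}(z).
\end{equation}
If $g(z)\le2D$, the path stays near one axis until $S$. By \eqref{zones}, \eqref{phase} then holds with $\sup U_W^{h,\lambda}$ on the right. So the left side of \eqref{phase} is finite for $z=0$. For large $N$ it is at most $A$ whenever $g(z)\in\{D,3D\}$.

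Now start from $\{g=2D\}$, and let $T$ be the exit time from the layer $\{D<g<3D\}$. Until $T$ we have $Y_t=e^{-\mu t}$. By the choice of $c_2$, the $2d$ processes $\exp(\pm c_2(Z_t-Z_0)\cdot e_i-\mu t)$ are supermartingales. Since $|Z_T-Z_0|\ge D$,
\[
E^h_zY_T\le2d\exp(-c_2D/\sqrt d)=2dA^{-2}.
\]
Call a \emph{cycle} an exit from the layer followed by a return to $\{g=2D\}$. The expected factor by which $Y$ is multiplied over a completed cycle is at most $2dA^{-2}\cdot\mu A$, and this is at most $1/2$ for large $N$. The expected integral of $Y$ over one cycle, completed or not, is at most $1/\mu+2d/A$. By continuity of the path, finitely many cycles occur in bounded time. Summing the geometric series gives $U_{V'}^{h,\lambda}(0)<\infty$ a.s. This proves \eqref{net}, and hence (i).

\emph{Step 5: using the channel.}
Let $x=\sigma v$ and $t=\eta N$. With probability at least $1-C\eta$, the origin lies in a good cube, at distance at least $(|x|+1)t$ from its boundary. On this event some axis $\Gamma$ runs beside the whole segment $[0,tx]$, at distance at most $C\eta t$.

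Let $\gamma$ follow the zigzag $y_\Gamma+\ell\zeta$, with first coordinate $s|x|$ at time $s\in[0,t]$. Its speed is $|x|/\cos\beta=\sigma$. For large $N$ we have $|\gamma_s-sx|\le C\eta t$, and $V'=b$ on $B(\gamma_s,\ell w)$ except during a total time at most $5\sqrt w\,t$. The Cameron--Martin formula and Jensen's inequality give the tube estimate (see \cite[p.~198]{Sz98})
\[
P_{\gamma_0}\Big(\sup_{s\le t}|Z_s-\gamma_s|<\ell w\Big)\ge c\exp\Big(-\frac{\sigma^2t}2-\frac{\lambda_dt}{(\ell w)^2}\Big).
\]
Hence, for large $N$, some $z\in B(\gamma_t,\ell w)$ satisfies
\[
-\log r_{V'}(t,\gamma_0,z)\le t\big(\tfrac12\sigma^2+b+C\sqrt w\big).
\]
Put $t'=(1+2\eta)t+2$. Apply \eqref{harnack} at both ends with $s=\eta t$, moving $\gamma_0$ to $0$ and $z$ to $t'x$. We obtain
\[
a_{V'}(t',0,t'x)\le t'\big(\tfrac12\sigma^2+b+C\sqrt w+C\eta\big).
\]
Off the event, $a_{V'}(t',0,t'x)\le Ct'$. For small $\eta$, (ii) now follows from \eqref{inf}. \qed

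\subsection{Proof of Theorem \ref{local}}

We first insert finitely many channels.

\begin{lemma}\label{finite}
Suppose that the action is free. Let $V\in\cV_M$, let $G$ be a supremum of channel functions, and let $\eps,R>0$. There is $V'\in\cV_M$ such that
\[
\Lambda_{V'}\le\max(\Lambda_V,G)+\eps\ \text{ on }\R^d,\qquad\Lambda_{V'}\ge G-\eps\ \text{ on }B(0,R),
\]
and $V'=V$ on $B(0,R)$ outside an event of probability $\eps$.
\end{lemma}

{\bf Proof.} By compactness there are finitely many triples $(v_j,b_j,\sigma_j)$ with $q_{v_j,b_j}\le G$ and $\sigma_j\ne0$ such that
\[
\max_j\big(\sigma_jv_j\cdot h-\tfrac12\sigma_j^2-b_j\big)\ge G(h)-\eps/2\qquad\text{on }B(0,R).
\]
Apply Proposition \ref{surgery} to each triple in turn, with errors whose sum is less than $\eps/2$. After step $j$, the current potential $\widetilde V$ satisfies $L_{\widetilde V}(\sigma_jv_j)<\frac12\sigma_j^2+b_j+\eps/2$. By Lemma \ref{bounded} this is an open condition in $L^1(\PP)$. By (iii) it survives the later steps if their errors are small enough. \qed

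The necessity of $L\le L_V$ in Theorem \ref{local} is the semicontinuity in Lemma \ref{bounded}. Assume now that $L\le L_V$, that is, $\Lambda_V\le\Lambda$. Fix $0<\eps<1$ and put $V^0=(1-\eps)V+\eps M$. By H\"older's inequality and the bound $\Lambda(h)\ge|h|^2/2-m(L)$,
\[
\Lambda_{V^0}(h)\le(1-\eps)\Lambda_V(h)+\eps\big(|h|^2/2-M\big)\le\Lambda(h)-\delta_0,\qquad\delta_0:=\eps(M-m(L))>0.
\]
We shall raise the free energy towards $\Lambda$, keeping a positive gap at every stage. The intermediate targets are slightly distorted copies of $\Lambda$, and the distortion will produce (O). Let $(B_k)$ be a sequence of $d\times d$ matrices which has every matrix as a cluster point. Put $R_0=1$.

\emph{The induction.}
Suppose that $V^{k-1}\in\cV_M$ satisfies $\Lambda_{V^{k-1}}\le\Lambda-\delta_{k-1}$ with $\delta_{k-1}>0$, and that $R_{k-1}\ge k$. For $\theta_k,\eta_k\in(0,1/k)$ put
\[
A_k=\mathrm{Id}+\eta_kB_k,\qquad G_k(h)=(1-\theta_k)\Lambda(A_kh)-3M\theta_k .
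\]
Choose first $\theta_k$ and then $\eta_k$ so small that $A_k$ is invertible, $(1-\theta_k)\|A_k\|^2\le1-\theta_k/2$, and
\begin{equation}\label{Gk}
G_k\le\Lambda-M\theta_k\ \text{ on }\R^d,\qquad G_k\ge\Lambda-\min(\delta_{k-1},1/k)\ \text{ on }B(0,k).
\end{equation}
Only the first inequality needs an argument. If $|h|^2\ge4M/\theta_k$, then
\[
(1-\theta_k)\Lambda(A_kh)\le(1-\theta_k/2)|h|^2/2\le|h|^2/2-M\le\Lambda(h).
\]
On the remaining ball, $\Lambda(A_kh)\le\Lambda(h)+M\theta_k$ for small $\eta_k$, and $-\theta_k\Lambda\le M\theta_k$.

By Lemma \ref{parabolas}, $G_k$ is a supremum of channel functions, since the transformation replaces $v$ by $\sqrt{1-\theta_k}\,A_k^{T}v$ and keeps $b\ge0$. Put $\delta_k=\frac12\min(\delta_{k-1},M\theta_k)$. Apply Lemma \ref{finite} to $V^{k-1}$ and $G_k$, with radius $R_{k-1}$ and error $\min(\delta_k,\eta_k^2,2^{-k}\eps)$. By \eqref{Gk}, the resulting potential $V^k$ satisfies
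\[
\Lambda_{V^k}\le\Lambda-\delta_k\ \text{ on }\R^d,\qquad|\Lambda_{V^k}-G_k|\le\eta_k^2\ \text{ on }B(0,k).
\]
Choose $t_k\ge k/\eta_k$ so that, with probability at least $1-2^{-k}$, the function $h\mapsto t_k^{-1}\log S^h_{t_k}$ for $V^k$ is within $\eta_k^2$ of $\Lambda_{V^k}$ on $B(0,k)$. Then choose $R_k\ge R_{k-1}+1$ so large that changing a $[0,M]$-valued potential outside $B(0,R_k)$ changes this function by at most $\eta_k^2$ on $B(0,k)$. This is possible because $S_{t_k}^h\ge e^{-Mt_k}$. The induction is complete.

\emph{The limit.}
Let $V'=\limsup_kV^k\in\cV_M$. Outside an event of probability $2^{-k}\eps$ we have $V'=V^k$ on $B(0,R_k)$. In particular $\EE|V'(0)-V(0)|\le2M\eps$. Let $F_k(h)=t_k^{-1}\log S^h_{t_k}$ for the potential $V'$. By the Borel--Cantelli lemma, a.s.\ for all large $k$,
\begin{equation}\label{Fk}
|F_k-G_k|\le3\eta_k^2\quad\text{on }B(0,k).
\end{equation}
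Now $G_k\to\Lambda$, and $F_k\to\Lambda_{V'}$ by Lemma \ref{bounded}. So $\Lambda_{V'}=\Lambda$ and $L_{V'}=L$.

\emph{Property {\rm(O)}.}
Lemma \ref{parabolas} gives $0\le\Lambda(h)-\Lambda(0)\le|h|^2/2$. Hence $\partial\Lambda(0)=\{0\}$, and the case $h=0$ follows from the LDP.

Fix $\omega$ for which \eqref{Fk} holds eventually, and let $h\ne0$. The directional derivative of $\Lambda$ at $h$ is the support function $\Phi$ of $\partial\Lambda(h)$. If $x$ is an exposed point of $\partial\Lambda(h)$, then $\Phi$ is differentiable at some $y$ with $\nabla\Phi(y)=x$. Take a subsequence along which $B_k\to B$, where $Bh=y$. For every $z\in\R^d$ we have $A_k(h+\eta_kz)=h+\eta_k(y+z+o(1))$. So \eqref{Fk} gives
\[
\frac1{\eta_kt_k}\log\int e^{\eta_kz\cdot Z_{t_k}}\,dQ^h_{t_k,\omega}=\frac{F_k(h+\eta_kz)-F_k(h)}{\eta_k}\longrightarrow\Phi(y+z)-\Phi(y).
\]
The limit is $z\cdot x+o(|z|)$ as $z\to0$, and $\eta_kt_k\to\infty$. The exponential Chebyshev inequality, with $z$ a small multiple of $\pm e_i$, shows that $Z_{t_k}/t_k\to x$ in probability along the subsequence. \qed

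\subsection{Proof of Theorem \ref{regular}}

We repeat the construction from $V^0\equiv M$, with a stronger upper bound at each step. For a Lipschitz $V\in\cV_M$ put
\[
u_t^h(z)=\frac{t|h|^2}2-\inf_{\gamma_0=z}\int_0^t\Big(\frac12|\dot\gamma_s-h|^2+V(\gamma_s)\Big)ds .
\]
By \cite{So,RT}, $\oH_V(h)=\lim_tu^h_t(0)/t$ a.s. The quantity $\sup_zu^h_t(z)$ is deterministic and subadditive in $t$, so $H_V^+(h):=\lim_tt^{-1}\sup_zu_t^h(z)$ exists. The function $H_V^+$ is convex and lies between $|h|^2/2-M$ and $|h|^2/2$.

For $\lambda>\oH_V(h)$ let
\[
\varphi(z)=h\cdot z+\sup_{t\ge0}\big(u^h_t(z)-\lambda t\big).
\]
Concatenation of paths gives $\varphi(z')-\varphi(z)\le\int(\frac12|\dot\gamma|^2+V(\gamma)+\lambda)$ for every path from $z$ to $z'$. Using straight paths with the best speed, we find that $\frac12|\nabla\varphi|^2\le V+\lambda$ a.e. The field $\varphi(z)-h\cdot z$ is stationary, and it is bounded by a deterministic constant if $\lambda>H_V^+(h)$. By Lemma \ref{agmon}(i),
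\begin{equation}\label{order}
\Lambda_V\le\oH_V\le H^+_V .
\end{equation}

\emph{The modified insertion.}
In the proof of Proposition \ref{surgery}, declare every cube good, and let $D\ge\rho$ be a large constant chosen \emph{before} $N$. Statement (ii) and the bound \eqref{sparse} are proved as before. We claim that (i) can be replaced by
\begin{equation}\label{plus}
H^+_{V'}\le\max(H_V^+,q)+\eps\quad\text{on }\R^d .
\end{equation}

Let $h\in\cN$ and $\lambda=\max(H_V^+(h),q(h))+\eps/4$, and take $\varphi$ as above. By (A), for each axis there is $\varphi_\Gamma$ with $\frac12|\nabla\varphi_\Gamma|^2\le W_\Gamma+\lambda$ and with $\varphi_\Gamma(z)-h\cdot z$ uniformly bounded. Let $\tilde\chi_\Gamma$ decrease linearly from $1$ to $0$ as the distance to $\Gamma$ goes from $D$ to $2D$. Put
\[
\varphi'=\varphi+\sum_\Gamma\tilde\chi_\Gamma(\varphi_\Gamma-\varphi).
\]
On $\{D\le g\le2D\}$ we have $V'=M$ and $|\nabla\varphi'|\le\sqrt{2(M+\lambda)}+O(1/D)$. Elsewhere $\frac12|\nabla\varphi'|^2\le V'+\lambda$ by \eqref{zones}. So $\frac12|\nabla\varphi'|^2\le V'+\lambda+\eps/4$ when $D$ is large. Since $\varphi'(z)-h\cdot z$ is bounded, integration along paths gives $H_{V'}^+(h)\le\lambda+\eps/4$. This proves \eqref{plus} on $B(0,K)$.

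Let $|h|\ge K$, and consider a path on $[0,T_h]$. If it stays within $\ell w$ of $\gamma_0+sh$, it spends at most $CwT_h$ in $\cC$. If it does not, then $\int|\dot\gamma-h|^2\ge(\ell w)^2/T_h\ge2MT_h/w$ by \eqref{K}. In both cases
\[
\int_0^{T_h}\Big(\frac12|\dot\gamma-h|^2+V'(\gamma)\Big)\ge(1-w)\int_0^{T_h}\Big(\frac12|\dot\gamma-h|^2+V(\gamma)\Big)-CwT_h .
\]
Summing over consecutive intervals gives $H^+_{V'}(h)\le H_V^+(h)+Cw$. This completes the proof of \eqref{plus}.

\emph{The cubes.}
We replace the Rokhlin lemma by an explicit packing. Take a Poisson process of intensity $n^{-d}$. For each of its points $y$, keep those cubes $y+k+[0,1)^d$, $k\in\Z^d$, which lie in $B(y,n^2)$ and in the open Voronoi cell of $y$. For $n=n(\eta)$ large, they cover the origin with probability at least $1-\eta$. Now dilate the whole picture by $N$. The packing is determined locally by the dilated Poisson process, within a range $C(\eta)N$. For different insertions we use independent processes, obtained from disjoint intervals of marks of one Poisson process on $\R^d\times[0,\infty)$.

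\emph{The limit.}
By \eqref{order} and \eqref{plus}, Lemma \ref{finite} and the induction in the proof of Theorem \ref{local} go through with $H^+$ in place of the free energy in every upper bound. We start from $V^0\equiv M$ and $\delta_0=M-m(L)$. The limit $V$ satisfies $\Lambda_V=\Lambda:=L^*$ and (O).

Since $H^+_{V^k}\le\Lambda-\delta_k$, we may also take $t_k$ so large that $u^h_{t_k}\le t_k\Lambda(h)$ for the potential $V^k$ and all $|h|\le k$. The minimizing paths in $u^h_{t_k}(0)$ stay within distance $(k+\sqrt{2M})t_k$ of the origin, and we take $R_k$ larger than this. Then $\oH_V\le\Lambda$. With \eqref{order} we get $\oH_V=\Lambda$.

\emph{The other properties.}
Number all the individual insertions $i=1,2,\dots$, and let $R^{(i)},D_i,N_i$ be their parameters. We are free to enlarge these, in this order.

Each insertion preserves smoothness, and $\mathrm{Lip}(V')\le\max(\mathrm{Lip}\,V,\mathrm{Lip}\,W)+C/D$. Taking $\ell$ and $D$ large at each insertion keeps all the Lipschitz constants below $1$. Almost surely each ball is changed only finitely often. So $V$ is smooth and $1$-Lipschitz. It is mixing, being a factor of a Poisson process.

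Let $\mathcal E_i$ be the event that an axis of insertion $i$ lies within distance $R^{(i)}+4D_i$ of the origin. By \eqref{sparse}, $\PP(\mathcal E_i)\le C_iN_i^{1-d}$. After insertion $i$ the potential has a range of dependence at most $r_i:=r_{i-1}+C_iN_i$. In both bounds $C_i$ does not depend on $N_i$. So we can arrange that
\[
\PP(\mathcal E_i)\le2^{-i}\min\big(r_i^{1-d+1/i},\,(R^{(i)}+7D_i)^{-d}\big),\qquad R^{(i+1)}\ge R^{(i)}+8D_i .
\]
For $r_{i-1}<|x|\le r_i$, compare $V$ with the potential after insertion $i-1$. This gives
\[
|\Cov(V(0),V(x))|\le C\sum_{j\ge i}\PP(\mathcal E_j)\le C|x|^{1-d+1/i},
\]
which is \eqref{cov}.

Let $u$ be a point of $\Z^d$ nearest to the origin such that $V=M$ on $B(u)$. If no $\mathcal E_i$ occurs, then $u=0$. If $\mathcal E_i$ is the last to occur, then the layer $\{D_i\le g\le3D_i\}$ of that insertion contains such a ball, with center within distance $R^{(i)}+7D_i$ of the origin, and no later insertion touches it. Hence $\EE|u|^d<\infty$. Moreover $\lambda_V=-\Lambda_V(0)=L(0)$ by \cite[Section 3.1]{Sz98}. So (BL) holds when $L(0)=0$.

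\emph{The converse.}
For a bounded Lipschitz potential, let $\mathcal A(t,y)$ be the minimum of $\int_0^t(\frac12|\dot\gamma|^2+V(\gamma))$ over paths from $0$ to $y$. By \cite{So,RT}, $(\oH_V)^*(x)=\lim_t\mathcal A(t,tx)/t$, and this function satisfies (L1) and (L2). Parametrizing the paths by $[0,1]$ gives, for $t=n/\sqrt s$,
\[
\frac{\mathcal A(t,nx)}t=\inf_{\gamma_0=0,\ \gamma_1=nx}\int_0^1\Big(\frac s{2n^2}|\dot\gamma|^2+V(\gamma)\Big).
\]
The right side is concave in $s$. Letting $n\to\infty$ gives (L3). \qed

\textbf{Proof of Corollary \ref{lyap}.}
Suppose that the $\alpha_\lambda$ are seminorms which are concave in $\lambda$ and satisfy \eqref{alpha}. Put $I(x)=\sup_{\lambda\ge0}(\alpha_\lambda(x)-\lambda)$. Then $I$ satisfies (L1), (L2) and $I(0)=0$. By concave duality,
\begin{equation}\label{dual}
\alpha_\lambda(x)=\inf_{t>0}t\big(\lambda+I(x/t)\big),\qquad\lambda>0 .
\end{equation}

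If the family comes from a potential satisfying (BL), then $I\in\cL$. For $x\neq0$, the function $I(\sqrt s\,x)$ is therefore the infimum of its tangent lines $b+\kappa s$, with $b\ge0$ and $\kappa>0$. By \eqref{dual}, $\alpha_\lambda(x)^2=\inf4\kappa(\lambda+b)$, which is concave in $\lambda$.

Conversely, suppose that $\alpha_\lambda(x)^2$ is concave in $\lambda$. Then $(s,\lambda)\mapsto\sqrt{s\,\alpha_\lambda(x)^2}-\lambda$ is jointly concave, so its supremum over $\lambda$ is concave in $s$. Thus $I\in\cL$. The potential given by Theorem \ref{regular} has the prescribed exponents for $\lambda>0$ by \eqref{dual}, and for $\lambda=0$ by continuity. \qed

\subsection{Application to Brownian motion with a constant drift}

For a unit vector $\xi$ and $a>0$, define the \emph{mobility}
\[
\mathsf m_\xi(a)=\frac1a\,\frac{d^+}{da}\Lambda_V(a\xi).
\]
Where $\Lambda_V$ is differentiable, this is the component of the limiting velocity along the drift $a\xi$, divided by $a$.

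\begin{prop}\label{mobility}
If $V$ is bounded or satisfies {\rm(BL)}, then $\mathsf m_\xi$ is non-decreasing, takes values in $[0,1]$, and satisfies $\int_0^\infty a(1-\mathsf m_\xi(a))\,da<\infty$.

Conversely, let $\mathsf m$ be a right-continuous function with these three properties. There is a potential as in Theorem \ref{main}{\rm(c)} for which, a.s., the following holds under $Q^h_{t,\omega}$ for all $h\ne0$. If $\mathsf m$ is continuous at $|h|$, then $Z_t/t\to\mathsf m(|h|)h$ in probability. Otherwise $Z_t/t$ converges to $\mathsf m(|h|)h$ along one sequence of times, and to $\mathsf m(|h|-)h$ along another.
\end{prop}

{\bf Proof.} By Theorem \ref{necessity} and Lemma \ref{parabolas}, $\Lambda_V(a\xi)$ is a supremum of affine functions of $a^2$ with slopes in $[0,1/2]$. This gives the first two properties. The third follows from $\Lambda_V(h)\ge|h|^2/2-m(L_V)$.

Conversely, put $\Lambda(h)=\int_0^{|h|}a\,\mathsf m(a)\,da$. This function is convex, and it equals $\psi(|h|^2)$ with $\psi$ convex. So $L=\Lambda^*$ satisfies (L1), (L2) and $L(0)=0$. Also,
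\[
L(\sqrt s\,x)=\sup_{y\ge0}\big(|x|\sqrt{sy}-\psi(y)\big)
\]
is concave in $s$, because the expression in parentheses is jointly concave. Apply Theorem \ref{regular}. The set $\partial\Lambda(h)$ is the segment from $\mathsf m(|h|-)h$ to $\mathsf m(|h|)h$, so the claims follow from the LDP and (O). \qed

\section{Examples}

\subsection{Transitions inside the ballistic phase}

In Proposition \ref{mobility}, take $\mathsf m=0$ on $(0,1)$, $\mathsf m=1/2$ on $[1,2)$ and $\mathsf m=1$ on $[2,\infty)$. The path is sub-ballistic for $|h|<1$ and ballistic for $|h|>1$. At $|h|=2$ there is a second transition, at which the velocity oscillates forever between $h/2$ and $h$.

One can equally let $\mathsf m$ jump at every rational number in $[1,2]$, or let it be a Cantor staircase there. The choice $\mathsf m(a)=\min(1,(a-1)_+^\gamma)$ gives a continuous ballistic transition with any exponent $\gamma>0$.

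\subsection{A prescribed set of sub-ballistic drifts}

Let $\mathcal K\subset\R^d$ be non-empty, compact, convex and symmetric, possibly with empty interior. Let $\Phi$ be its support function. The family
\[
\alpha_\lambda(x)=\sqrt{\Phi(x)^2+2\lambda|x|^2}
\]
satisfies the conditions of Corollary \ref{lyap}. The corresponding potential has $\alpha_0=\Phi$ and $\{\Lambda_V=0\}=\mathcal K$. So every seminorm is a Lyapunov exponent $\alpha_0$.

\subsection{Poissonian potentials}

Lacoin's potential and the Poissonian potentials with polynomial tails satisfy (BL) \cite[Section 4]{BL}. They are unbounded, and the former is discontinuous. By Proposition \ref{mobility}, their mobility is non-decreasing.

If the law is rotation invariant, then $I_V(x)=f(|x|)$, where $f'$ is non-decreasing and $f'(r)/r$ is non-increasing. Hence $I_V$ is locally $C^{1,1}$ away from the origin.

Theorem \ref{local} applies to the truncations $V\wedge M$ of these potentials. Every $L\in\cL$ with $L\le L_{V\wedge M}$ is realized by a function of the same Poisson cloud which is arbitrarily close to $V\wedge M$ in $L^1(\PP)$.

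\subsection{Periodic potentials}

\begin{prop}
Let $V$ range over the smooth functions $\R^d\to[0,M]$ which are $n\Z^d$-periodic for some $n$. For locally uniform convergence, the sets $\{\Lambda_V\}$ and $\{\oH_V\}$ both have closure $\{L^*:L\in\cL,\ m(L)\le M\}$.
\end{prop}

{\bf Proof.} A periodic function with a uniform random shift is an ergodic potential. The last set is closed, and it contains the other two by Theorems \ref{necessity} and \ref{regular}.

For the other inclusion we may assume that $m(L)<M$, after replacing $L$ by $(1-\theta)L+\theta|x|^2/2$ with $\theta$ small. Start from $V\equiv M$, and apply Lemma \ref{finite} with $G=L^*$ and the modified insertion \eqref{plus}. At each insertion use a periodic packing: keep the cubes of a grid, oriented along the channel, which fit in a much larger period cell, and take the new period to be a multiple of the old one. The result is smooth and periodic. By \eqref{order} it satisfies
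\[
L^*-\eps\le\Lambda_V\le\oH_V\le H_V^+\le L^*+\eps\qquad\text{on }B(0,R).
\]
Since $\eps$ and $R$ are arbitrary, the claim follows. \qed

The function $\oH_V$ does not change when space is rescaled. The proposition therefore also gives the closure of the set of Mather $\alpha$-functions of the Lagrangians $\frac12|\dot x|^2+V(x)$, $0\le V\le M$, on the fixed torus $\R^d/\Z^d$.

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{AB} K. S. Alexander and Q. Berger, Geodesics toward corners in first passage percolation, \emph{J. Stat. Phys.} 172 (2018).

\bibitem{AT} S. N. Armstrong and H. V. Tran, Stochastic homogenization of viscous Hamilton--Jacobi equations and applications, \emph{Anal. PDE} 7 (2014).

\bibitem{BE} Y. Bakhtin and B. Edidin, Differentiability of shape function for piecewise smooth Lagrangians in Poissonian random environments, arXiv:2610.29966.

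\bibitem{Bo} D. Boivin, First passage percolation: the stationary case, \emph{Probab. Theory Related Fields} 86 (1990).

\bibitem{BL} D. Boivin and T. T. H. L\^e, Quenched large deviations for Brownian motion in a random potential, arXiv:1901.05660.

\bibitem{CL} R. Carmona and J. Lacroix, \emph{Spectral theory of random Schr\"odinger operators}, Birkh\"auser, 1990.

\bibitem{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem{DFP} B. Devyver, M. Fraas and Y. Pinchover, Optimal Hardy weight for second-order elliptic operator: an answer to a problem of Agmon, \emph{J. Funct. Anal.} 266 (2014).

\bibitem{HM} O. H\"aggstr\"om and R. Meester, Asymptotic shapes for stationary first passage percolation, \emph{Ann. Probab.} 23 (1995).

\bibitem{He} G. A. Hedlund, Geodesics on a two-dimensional Riemannian manifold with periodic coefficients, \emph{Ann. of Math.} 33 (1932).

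\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

\bibitem{JTY} W. Jing, H. V. Tran and Y. Yu, Effective fronts of polytope shapes, arXiv:1909.11067.

\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S. R. S. Varadhan, Stochastic homogenization of Hamilton--Jacobi--Bellman equations, \emph{Comm. Pure Appl. Math.} 59 (2006).

\bibitem{Li} D. A. Lind, Locally compact measure preserving flows, \emph{Adv. Math.} 15 (1975).

\bibitem{LS} P.-L. Lions and P. E. Souganidis, Homogenization of ``viscous'' Hamilton--Jacobi equations in stationary ergodic media, \emph{Comm. Partial Differential Equations} 30 (2005).

\bibitem{LTY} S. Luo, H. V. Tran and Y. Yu, Some inverse problems in periodic homogenization of Hamilton--Jacobi equations, \emph{Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{RT} F. Rezakhanlou and J. E. Tarver, Homogenization for stochastic Hamilton--Jacobi equations, \emph{Arch. Ration. Mech. Anal.} 151 (2000).

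\bibitem{Ru14} J. Ruess, A variational formula for the Lyapunov exponent of Brownian motion in stationary ergodic potential, \emph{ALEA} 11 (2014), 679--709.

\bibitem{Ru16} J. Ruess, Continuity results and estimates for the Lyapunov exponent of Brownian motion in stationary potential, \emph{Braz. J. Probab. Stat.} 30 (2016), 435--463.

\bibitem{Sc} C. Schroeder, Green's functions for the Schr\"odinger operator with periodic potential, \emph{J. Funct. Anal.} 77 (1988), 60--87.

\bibitem{So} P. E. Souganidis, Stochastic homogenization of Hamilton--Jacobi equations and some applications, \emph{Asymptot. Anal.} 20 (1999).

\bibitem{Sz94} A.-S. Sznitman, Shape theorem, Lyapounov exponents, and large deviations for Brownian motion in a Poissonian potential, \emph{Comm. Pure Appl. Math.} 47 (1994).

\bibitem{Sz98} A.-S. Sznitman, \emph{Brownian motion, obstacles and random media}, Springer, 1998.

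\end{thebibliography}

\end{document}
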